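\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}

\begin{document}

\title{Mean curvature flow with surgery without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a mean curvature flow with surgery starting from any
closed embedded hypersurface in $\reals^{n+1}$, in any dimension. No
assumption is made on its curvature or on the singularities it
develops. A surgery occurs when the curvature reaches a threshold
$H$, and is carried out by solving a variational problem at a small
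scale. As $H\to\infty$ the flows, started from a slight thickening of
the enclosed region, converge to level set flow. For a suitable
choice of scale the total area added by surgery tends to zero, and
the area measures subconverge to a Brakke flow.
\end{abstract}

\maketitle

\section*{Introduction}

Mean curvature flow with surgery was introduced by Huisken and
Sinestrari~\cite{HS} for two-convex hypersurfaces of dimension
$n\geq 3$. Lauer~\cite{La13} and Head~\cite{He13} showed that it
converges to level set flow~\cite{CGG91,ES91} as the curvature
threshold tends to infinity. Level set flow, however, exists for all
initial data, and one may ask whether it can always be approximated
by classical solutions that are cut only where they become nearly
singular. In this paper we show that it can.

A closed solution of mean curvature flow can be continued as long as
its second fundamental form $A$ is bounded. The known ways of
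performing surgery when $|A|$ becomes large all begin by identifying
the geometry there. Brendle and Huisken~\cite{BH16} treated mean
convex surfaces in $\reals^3$, and Haslhofer and Kleiner~\cite{HK17}
treated two-convex hypersurfaces for all $n\geq 2$.
Daniels-Holgate~\cite{DH22} replaced two-convexity by the assumption
that all singularities are spheres or neck-pinches, which holds for
generic surfaces in $\reals^3$ by~\cite{BK23,CCMS24,CCS23}. Recently
Sz\'ekelyhidi~\cite{Sz26} reached all mean convex hypersurfaces, by
using small isotopies to steer the flow through nondegenerate
cylindrical singularities; see also~\cite{BSW26,DHS26}. In each case
the singularities are cylindrical or spherical. For a general
hypersurface no such description holds, and when $n\geq 3$ it is not
even known whether tangent flows have multiplicity one. Our
construction uses no information about singularities.

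\begin{thmA}
Every closed embedded hypersurface in $\reals^{n+1}$, $n\geq 1$, has
a mean curvature flow with surgery for each sufficiently large $H$
and each scale $\rho\in[C_0(n)/H,1]$. A surgery lowers $\max|A|$ from
$H$ to at most $H/2$. It changes the hypersurface only near points
where it cannot be touched from both sides by balls of radius $\rho$.
It multiplies the area by at most $1+C_1(n)(\rho H)^{-6}$, and does
not increase the area if $n\leq 6$.
\end{thmA}

\begin{thmB}
As $H\to\infty$ and $\rho\to 0$, the flows with surgery starting from
the $\rho$-neighborhood of the enclosed region converge to the level
set flow of that region. If $\rho H^{2/3}\to\infty$, then the total
area added and the total volume moved by surgeries tend to zero, and
the area measures subconverge to an integral Brakke flow.
\end{thmB}

The initial thickening serves to select the level set flow when the
evolution is not unique. It can be omitted for mean convex and for
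generic initial data. Precise statements are given in Sections~2
and~3.

The starting point is Lauer's observation that convergence depends on
a single property of the Huisken--Sinestrari surgery: it never cuts
into a ball of definite size. We impose this property on both sides
of the hypersurface and achieve it in two steps. First we replace the
enclosed region $K$ by a minimizer of
$$
\text{Area}(\partial E)+\lambda\,\text{Vol}(E\sd K),
\qquad \lambda\approx\rho^{-1}.
$$
This removes thin necks and thin sheets, but may leave singularities.
Then we interpose a hypersurface of bounded curvature between the
balls of radius about $1/H$ inside $E$ and those outside. There may
be on the order of $H^2$ surgeries, so the second step has to be very
cheap. The main estimate, Lemma~\ref{gap}, shows that it is, because
the singular set of a minimizer has codimension seven.

Both steps have precedents. The functional is that of Chan and
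Esedo\=glu~\cite{CE05}, and the fact that its minimizers retain large
balls is known; see~\cite{Al07,Vi07}. Restarting a flow from an
interposed $C^{1,1}$ hypersurface is Ilmanen's device for proving the
avoidance principle~\cite{I93}, and we need a version with uniform
bounds. Brakke~\cite{Br78} and Kim and Tonegawa~\cite{KT17} construct
weak solutions by alternating small area-reducing deformations with a
regularized motion of varifolds. Here the motion between surgeries is
the classical flow of an embedded hypersurface.

The generality has a price. Our surgeries need not be standard neck
replacements and we do not restrict their topological type, so we
obtain no classification theorem like that of~\cite{HS}. At the
instant of a surgery the new hypersurface is only $C^{1,1}$. We also
do not prove that the convergence is smooth on the regular part of
the limit after the first singular time.

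\section{Weak solutions and flows with surgery}

In this section we fix the three notions of solution that will be
compared, and record the barrier argument of~\cite{La13}.

\begin{notation}
A \emph{domain} is a compact subset of $\reals^{n+1}$, possibly empty
or disconnected, which is the closure of its interior and whose
boundary is an embedded $C^{1,1}$ hypersurface. Bounds on $|A|$ are
understood almost everywhere. For a measurable set $E$ we write $|E|$
for its volume, $\mu_E$ for its perimeter measure and $P(E)$ for its
perimeter. Sets other than domains and weak set flows are usually
considered up to null sets. Balls are open, and $C,c$ denote positive
constants depending only on $n$ unless stated otherwise.
\end{notation}

\begin{defn}[Level Set Flow]
A family of closed sets $\{L_t\}_{t\geq0}$ with closed space-time
track is a \emph{weak set flow} if any smooth closed mean curvature
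flow that is disjoint from it at one time remains so at later times.
The \emph{level set flow} $K_t$ of a compact set $K$ is the largest
weak set flow starting from $K$. Its space-time track is denoted
$\widehat K$.
\end{defn}

We use the following facts from~\cite{CGG91,ES91} and
\cite[\S10]{I94}. The distance from a weak set flow to either of the
closed regions bounded by a smooth closed solution is nondecreasing,
once it is positive. Let $u_0$ be the function
$d(\cdot,K)-d(\cdot,\reals^{n+1}\setminus K)$ truncated at $\pm1$,
and let $u$ be the viscosity solution of the level set equation with
initial value $u_0$. Then $u$ is continuous and equals $1$ outside a
compact subset of space-time. The sets $\{u\leq c\}$ and
$\{u\geq c\}$ are tracks of weak set flows, and
$\widehat K=\{u\leq 0\}$.

\begin{defn}[Brakke Flow]
A family of Radon measures $\{\mu_t\}_{t\geq0}$ is an \emph{integral
Brakke flow} if for almost every $t$ it is the weight of an integral
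$n$-varifold with mean curvature $\vec H$, if $\vec H$ is locally
square integrable in space-time, and if
\begin{equation}\label{brakke}
\mu_t(\phi)-\mu_s(\phi)\leq\int_s^t\!\!\int
\big(\partial_\tau\phi+\nabla\phi\cdot\vec H-\phi|\vec H|^2\big)
\,d\mu_\tau\,d\tau
\end{equation}
for all $0\leq s<t$ and all nonnegative
$\phi\in C^2_c(\reals^{n+1}\times[0,\infty))$.
\end{defn}

We say that $F$ \emph{respects the $r$-balls} of $E$ if every ball of
radius $r$ contained in $E$ is contained in $F$, and every ball of
radius $r$ disjoint from $E$ is disjoint from $F$. The same is then
true of all larger balls. Let $G_r(E)$ be the set of points lying in
no ball of either kind. If $F$ respects the $r$-balls of $E$, then
$E\sd F\subset G_r(E)$.

\begin{defn}[Surgery]\label{surgery}
A \emph{mean curvature flow with surgery} with parameters $(H,\rho)$
consists of times $0=t_0<t_1<\dots<t_m$ and domains $(K_H)_t$, which
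are empty for $t\geq t_m$, such that for $1\leq i\leq m$:
\newline 1) On $[t_{i-1},t_i)$ the boundaries move by mean curvature,
with $|A|<H$. They are smooth for $t>t_{i-1}$ and continuous in $C^1$
at $t_{i-1}$.
\newline 2) As $t\uparrow t_i$ the domains converge smoothly to a
domain $K_i^-$ with $\max|A|=H$.
\newline 3) The domain $K_i^+=(K_H)_{t_i}$ satisfies $|A|\leq H/2$
and respects the $\rho$-balls of $K_i^-$.

We write $K_H\subset\reals^{n+2}$ for the closure of the space-time
track.
\end{defn}

\begin{rem}\label{local}
Condition 3) makes the surgery local. Call $p\in\partial K_i^-$
\emph{round} if $\partial K_i^-$ is touched at $p$ from both sides by
balls of radius $\rho$ that do not meet it. Let
$x\notin\partial K_i^-$. If $d(x,\partial K_i^-)\geq\rho$, or if the
nearest boundary point is round, then $x\notin G_\rho(K_i^-)$. Hence
$K_i^+$ and $K_i^-$ coincide outside the closed $\rho$-neighborhood
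of the points that are not round.
\end{rem}

\begin{rem}\label{time}
From a closed embedded $C^{1,1}$ hypersurface with $|A|\leq H/2$
there is a flow as in 1) and 2), and it lasts for time at least
$H^{-2}$. This is standard. One approximates the hypersurface in
$C^1$ by smooth ones with nearly the same curvature bound, and uses
$(\partial_t-\Delta)|A|^2\leq2|A|^4$ together with the interior
estimates for derivatives of $A$.
\end{rem}

\begin{lem}\label{barrier}
Let $L_t$ be a weak set flow. If $d(L_t,(K_H)_t)\geq\rho$ at $t=0$,
then this holds at all times, both before and after each surgery. The
same is true with $(K_H)_t$ replaced by its complement.
\end{lem}

\begin{proof}
Between surgery times the distance does not decrease. At time $t_i$
each ball $B_\rho(x)$ with $x\in L_{t_i}$ is disjoint from $K_i^-$,
or respectively contained in it. By 3) it stays so after the surgery.
\end{proof}

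The proof applies equally to a flow that has been constructed only up
to some time. If $\rho\leq1$ and $(K_H)_0\subset B_R(0)$, we may take
$L_t$ to be the exterior of a shrinking sphere of initial radius
$R+1$. It follows that $K_H$ stays in $B_{R+1}(0)$ and cannot survive
beyond time
\begin{equation}\label{T}
T=(R+1)^2/2n.
\end{equation}

\section{Existence}

We now construct the surgery.

\begin{thmA}
There are constants $C_0,C_1$, depending only on $n\geq1$, with the
following property. Let $K\subset\reals^{n+1}$ be a nonempty domain
with $|A|\leq H/2$, and let $C_0/H\leq\rho\leq1$. Then there is a
mean curvature flow with surgery with parameters $(H,\rho)$ and
$(K_H)_0=K$, such that $t_i-t_{i-1}\geq H^{-2}$. With
$\epsilon=C_1(\rho H)^{-6}$, each of its surgeries satisfies
\begin{equation}\label{area}
P(K_i^+)+\rho^{-1}|K_i^+\sd K_i^-|\leq(1+\epsilon)P(K_i^-)
\end{equation}
and, for every nonnegative $\phi\in C^1_c(\reals^{n+1})$,
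\begin{equation}\label{weighted}
\mu_{K_i^+}(\phi)\leq\mu_{K_i^-}(\phi)
+\|\phi\|_{C^1}\big(|K_i^+\sd K_i^-|+\epsilon P(K_i^-)\big).
\end{equation}
If $n\leq6$, then in addition $P(K_i^+)\leq P(K_i^-)$.
\end{thmA}

A set $E$ of locally finite perimeter is a
\emph{$\lambda$-minimizer} if
$\mu_E(U)\leq\mu_F(U)+\lambda|E\sd F|$ whenever $E\sd F$ is compactly
contained in a ball $U$. Theorem~A is a consequence of three lemmas.
The first two are the two steps of the surgery, and the third bounds
the cost of the second step.

\begin{lem}\label{min}
Let $K$ be a domain, $\rho>0$ and $\lambda=(n+2)/\rho$. There is a
bounded $\lambda$-minimizer $E$ which respects the $\rho$-balls of
$K$ and satisfies, for every nonnegative $\phi\in C^1(\reals^{n+1})$,
\begin{equation}\label{step1}
\mu_E(\phi)+\lambda\int_{E\sd K}\phi\leq\mu_K(\phi)
+\int_{E\sd K}|\nabla\phi|.
\end{equation}
\end{lem}

\begin{lem}\label{interpose}
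There is $C_2=C_2(n)$ such that for every bounded set $E$ of finite
perimeter and every $r>0$ there is a domain $F$ with $|A|\leq C_2/r$
which respects the $r$-balls of $E$ and satisfies, for every
nonnegative $\phi\in C^1(\reals^{n+1})$,
\begin{equation}\label{step2}
\mu_F(\phi)\leq\mu_E(\phi)
+\int_{E\sd F}\Big(|\nabla\phi|+\frac{C_2}{r}\phi\Big).
\end{equation}
If $n\leq6$ we may also require $P(F)\leq P(E)$.
\end{lem}

\begin{lem}\label{gap}
If $E$ is a bounded $\lambda$-minimizer and $0<r\leq1/\lambda$, then
$$
|G_r(E)|\leq Cr(\lambda r)^6P(E).
$$
\end{lem}

The proofs use the regularity theory of $\lambda$-minimizers. For
such a set $\partial E$ means the support of $\mu_E$, and points of
the reduced boundary are called regular. The first three facts below
are in \cite[Theorems 21.11, 21.13, 21.14 and 28.1]{Ma12}.

\smallskip
\noindent (R1) If $x\in\partial E$ and $s\leq1/\lambda$, then
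$\mu_E(B_s(x))\geq cs^n$.

\noindent (R2) Any sequence of $1$-minimizers has a subsequence
converging in $L^1_{\rm loc}$ to a $1$-minimizer. The perimeter
measures converge weakly, and the boundaries converge locally in the
Hausdorff sense.

\noindent (R3) The singular part of $\partial E$ is closed and has
Hausdorff dimension at most $n-7$. It is empty if $n\leq6$.

\noindent (R4) If $E_j\to E$ as in (R2) and $y$ is a regular point of
$\partial E$, then in a fixed ball about $y$, for large $j$,
$\partial E_j$ is a graph with uniformly bounded $C^{1,3/4}$ norm and
$E_j$ lies on one side of it.
\smallskip

Here (R4) is Allard's regularity theorem~\cite{Al72} with exponent
$p=4n$. It applies because $\mu_E$ has density one at $y$, the
measures converge, and the generalized mean curvature of
$\partial E_j$ is bounded by $1$.

We also need two inequalities for a ball $B$ of radius $s$ and a set
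$F$ of finite perimeter:
\begin{equation}\label{ball}
\begin{split}
P(F\cup B)&\leq P(F)+\tfrac{n+1}{s}|B\setminus F|,\\
P(F\setminus B)&\leq P(F)+\tfrac{n+1}{s}|B\cap F|.
\end{split}
\end{equation}
The divergence theorem for the radial vector field gives
$P(F\cap B)\geq\frac{n+1}{s}|F\cap B|$, with equality when
$F\supset B$. Together with $P(F\cup B)+P(F\cap B)\leq P(F)+P(B)$
this gives the first inequality. The second follows by taking
complements.

\begin{proof}[Proof of Lemma~\ref{min}]
Let $J(F)=P(F)+\lambda|F\sd K|$. Intersecting $F$ with a ball that
contains $K$ does not increase $J$, so $J$ has a bounded minimizer
$E$. By the triangle inequality $E$ is a $\lambda$-minimizer. If
$B\subset K$ is a ball of radius $\rho$, then \eqref{ball} gives
$$
J(E\cup B)\leq J(E)-\rho^{-1}|B\setminus E|,
$$
and so $B\subset E$. Balls disjoint from $K$ are treated in the same
way.

To prove \eqref{step1} we may assume that $\phi$ is smooth with
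compact support. For $s>0$ let $U_s=\{\phi>s\}$, and compare $E$ with
$(K\cap U_s)\cup(E\setminus U_s)$. The formula for the perimeter of
such a set \cite[Theorem 16.16]{Ma12} gives, for almost every $s$,
$$
\mu_E(U_s)+\lambda|(E\sd K)\cap U_s|\leq\mu_K(U_s)
+\mathcal H^n\big(\{\phi=s\}\cap(E\sd K)\big).
$$
Now integrate in $s$ and use the coarea formula.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{interpose}]
By scaling we may assume $r=1$. It suffices to find a domain $F$ that
respects the unit balls of $E$ and has $|A|\leq C$, together with a
$C$-Lipschitz vector field $X$ that satisfies $|X|\leq1$ and equals
the outer normal on $\partial F$. Indeed, then
$$
\mu_F(\phi)=\int_F\dv(\phi X)
\leq\int_E\dv(\phi X)+\int_{E\sd F}|\dv(\phi X)|,
$$
and the integral over $E$ is at most $\mu_E(\phi)$.

Let $I$ and $O$ be the sets of centers of the unit balls contained in
$E$ and disjoint from $E$, respectively. They are closed, and
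$d(I,O)\geq2$. If $I$ is empty we take $F=\emptyset$, so assume it is
not. Write $d_I,d_O$ for the distance functions and put
$$
a=1-d_I^2,\qquad b=d_O^2-1.
$$
Then $a\leq b$, because $d_I+d_O\geq2$. Moreover $a+|x|^2$ is convex
and $b-|x|^2$ is concave.

We first insert a $C^{1,1}$ function between $a$ and $b$, as in
Ilmanen's lemma~\cite{I93,Be10}, using a convex envelope
(compare~\cite{KK01}). Let $f=b+|x|^2$, let $\bar f$ be its convex
envelope, and set $g=\bar f-|x|^2$. Then $a\leq g\leq b$. If
$x=\sum\theta_kx_k$ is a convex combination, then
$$
\bar f(x+v)+\bar f(x-v)\leq\sum\theta_k\big(f(x_k+v)+f(x_k-v)\big)
\leq2\sum\theta_kf(x_k)+4|v|^2.
$$
Taking the infimum shows that the second differences of $\bar f$ lie
between $0$ and $4|v|^2$. Hence $g\in C^{1,1}$ and
$-2\leq D^2g\leq2$.

Fix $\delta=1/100$ and let $Z=\{|g|\leq\delta,\ |\nabla g|\leq1\}$.
This set is compact, since $g\leq-1$ on $O$.

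\smallskip
{\bf Claim:} $d_I>1+\delta$ and $d_O>1+\delta$ on $Z$.
\smallskip

Suppose $|g(x)|\leq\delta$ and $d_I(x)\leq1+\delta$. Let $p\in I$ be
nearest to $x$ and put $h(y)=g(y)-1+|y-p|^2$. Then $h\geq0$,
$D^2h\leq4$ and $h(x)\leq4\delta$, so
$|\nabla h(x)|^2\leq8h(x)\leq32\delta$. Also $|x-p|^2\geq1-\delta$,
because $a(x)\leq\delta$. Therefore
$$
|\nabla g(x)|\geq2\sqrt{1-\delta}-\sqrt{32\delta}>1,
$$
and $x\notin Z$. For $O$ we use $h(y)=|y-p|^2-1-g(y)$ in the same
way. The claim follows.

So $g$ may be changed freely within distance $\delta$ of $Z$. We use
this freedom to make $0$ a uniformly regular value, by a simple form
of Donaldson's local perturbation scheme~\cite{Do96}. For a function
$h$ write $N(h)=|h|+|\nabla h|$. Note that $N(g)>\delta$ outside $Z$.

Choose a cutoff $\chi$ that equals $1$ on the $\delta/2$-neighborhood
of $Z$ and is supported in the $\delta$-neighborhood, with derivative
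bounds depending only on $n$. Let $\tilde g$ be the mollification of
$g$ at a small scale depending only on $n$, and let
$g_0=g+\chi(\tilde g-g)$. We can arrange that $N(g_0-g)\leq\delta/4$
and $|D^2g_0|\leq C$ everywhere. On the $\delta/2$-neighborhood of
$Z$ the function $g_0$ is smooth, and its derivatives of each order
$k\geq0$ are bounded in terms of $n$ and $k$.

Cover $Z$ by the closed cubes $Q$ that meet it in a grid of cubes of
diameter $\delta/8$. Divide them into $2^{n+1}$ classes so that
within each class the concentric cubes $2Q$ have disjoint interiors.
Let $\psi_Q$ be translates of a fixed bump function, equal to $1$
near $Q$ and supported in the interior of $2Q$. We use the following
consequence of Sard's theorem. Given bounds on the derivatives of all
orders of a function $h$ on $2Q$, and given $\eta>0$, there is
$\eta'>0$ depending only on these data such that
$$
N(h+w)\geq\eta'\ \text{ on }Q
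\quad\text{for some constant } w \text{ with } |w|\leq\eta.
$$
Otherwise a sequence of counterexamples with $\eta'\to0$ would
subconverge smoothly, and choosing $-w$ to be a regular value of the
limit would give a contradiction.

Define $g_j=g_{j-1}+\sum w_Q\psi_Q$ for $j=1,\dots,2^{n+1}$, where
the sum is over the $j$th class. The constants
$|w_Q|\leq\eta_j\leq1$ are chosen so that $N(g_j)\geq\eta_j'$ on the
cubes of that class. The derivative bounds needed for this are the
same at every stage. Choose the $\eta_j$ successively, depending only
on $n$, so small that all the perturbations together change $N$ by at
most $\delta/4$, and those after stage $j$ change it by at most
$\eta_j'/2$. The final function $g_*$ satisfies
$$
|D^2g_*|\leq C,\qquad N(g_*)\geq c\quad\text{on }\reals^{n+1},
$$
and by the claim it agrees with $g$ on $\{d_I<1\}\cup\{d_O<1\}$.

Let $F=\{g_*\geq0\}$. We have $g_*\geq a>0$ on $\{d_I<1\}$ and
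$g_*\leq b<0$ on $\{d_O<1\}$, so $F$ is bounded and respects the unit
balls of $E$. Since $|\nabla g_*|\geq c$ on $\{g_*=0\}$, it is a
domain with $|A|\leq C$. We take
$X=-\nabla g_*/\max(|\nabla g_*|,c)$. This completes the proof except
for the last assertion.

Now suppose $n\leq6$. In this case we instead let $F$ minimize
perimeter among all sets that respect the unit balls of $E$. These
sets lie in a fixed ball and $E$ is one of them, so $F$ exists and
$P(F)\leq P(E)$. Any other set $F'$ is made admissible by adding
$\{d_I<1\}$ and removing $\{d_O<1\}$. Doing this one ball at a time,
and using \eqref{ball} and lower semicontinuity, we find
$P(F)\leq P(F')+(n+1)|F\sd F'|$. Thus $F$ is an $(n+1)$-minimizer. By
(R2)--(R4), within distance $c$ of each of its points $\partial F$ is
the graph over the tangent plane of a function $v$ with $|Dv|\leq1$
and
$$
\dv(\alpha Dv)=\beta,\qquad\alpha=(1+|Dv|^2)^{-1/2},\quad
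|\beta|\leq n+1.
$$
We have $\beta=0$ away from the contact set
$\Gamma=\partial F\cap(\{d_I=1\}\cup\{d_O=1\})$.

The rest is the usual argument for obstacle problems. At $q\in\Gamma$
the graph is touched by a unit ball, so after choosing the
orientation $w=v+|y|^2$ is nonnegative near $0$ and $w(0)=0$. It
solves $\dv(\alpha Dw)=\beta+\dv(2\alpha y)$. The Harnack inequality
\cite[Theorems 8.17 and 8.18]{GT} gives $w\leq Cs^2$ on $B_s$, and
hence $|v(y)|\leq C|y|^2$ for $|y|\leq c$.

Next let $p\in\partial F$ be at a small distance $s>0$ from $\Gamma$,
and use the graph over the tangent plane at a nearest point
$q\in\Gamma$. Within distance $s/2$ of $p$ the graph is minimal and
$|v|\leq Cs^2$. Interior estimates give $|Dv|\leq Cs$ and
$|D^2v|\leq C$ within distance $cs$ of $p$. Combined with
$|v(y)|\leq C|y|^2$, this shows that $\partial F$ deviates at most
quadratically from its tangent plane at $p$, with a uniform constant.
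At points a definite distance from $\Gamma$ the same follows directly
from interior estimates. So every point of $\partial F$ is touched
from both sides by balls of radius $c$. Hence $F$ is a domain with
$|A|\leq C$, and we take $X$ to be the gradient of the signed
distance function times a cutoff.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{gap}]
We first prove a local estimate, in the spirit of~\cite{CN13}. For
$L\geq1$ let
$$
\omega(L)=\sup\frac{|G_r(E)\cap B_s(x)|}{r^7s^{n-6}},
$$
where the supremum is over all $\lambda>0$, all $\lambda$-minimizers
$E$, all $x$, and all $r\leq s\leq\min(Lr,1/\lambda)$. The ratio is
scale invariant and at most $C(s/r)^7$. So $\omega$ is finite and
nondecreasing.

\smallskip
{\bf Claim:} $\omega$ is bounded.
\smallskip

If not, then after rescaling there are $1$-minimizers $E_j$ and radii
$r_j\in[1/j,1]$ with
\begin{equation}\label{bad}
|G_{r_j}(E_j)\cap B_1(0)|\geq\tfrac34\,\omega(j)\,r_j^7,\qquad
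\omega(j)\to\infty.
\end{equation}
In particular $r_j\to0$. Pass to a subsequence with $E_j\to E$ as in
(R2). Note that $G_{r}(E_j)$ lies within distance $r$ of
$\partial E_j$.

Let $y$ be a regular point of $\partial E$. By (R4) there are
$s,M>0$ such that, for large $j$ and all
$p,q\in\partial E_j\cap B_{3s}(y)$,
$$
|(q-p)\cdot\nu(p)|\leq M|q-p|^{7/4},
$$
where $\nu$ is the unit normal. Fix $p\in\partial E_j\cap B_{2s}(y)$
and write $q-p=w\pm z\nu(p)$ with $w\perp\nu(p)$ and $z\geq0$. Put
$r=r_j$. If $j$ is large and $|q-p|\leq4r$, then $Mz^{7/4}\leq z/2$.
Young's inequality then gives
$$
z\leq2M|w|^{7/4}\leq\frac{|w|^2}{2r}+h,\qquad h=CM^8r^7.
$$
On the other hand, every point $p+w\pm z\nu(p)$ of the two balls
$B_r(p\pm(r+h)\nu(p))$ has $z>h+|w|^2/2r$. So these balls do not meet
$\partial E_j$, and they contain the points $p\pm z\nu(p)$ with
$h<z\leq r$. Taking $p$ to be the boundary point nearest to a given
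point of $G_r(E_j)\cap B_s(y)$, we see that this set lies within
distance $h$ of $\partial E_j$. Thus
\begin{equation}\label{good}
|G_{r_j}(E_j)\cap B_s(y)|\leq C_y\,r_j^7
\end{equation}
for large $j$, with $C_y$ independent of $j$.

By (R3), the singular part of $\partial E\cap\overline{B_1(0)}$ is
covered by finitely many balls of radii $s_k\leq1$ with
$\sum s_k^{n-6}\leq1/2$. (If $n\leq6$ no balls are needed.) The rest
of $\partial E\cap\overline{B_1(0)}$ is covered by finitely many
balls on which \eqref{good} holds. For large $j$ all these balls
together cover $G_{r_j}(E_j)\cap B_1(0)$, and
$r_j\leq s_k\leq jr_j$. The definition of $\omega(j)$ gives
$$
|G_{r_j}(E_j)\cap B_1(0)|\leq\big(\tfrac12\omega(j)+C'\big)r_j^7
$$
with $C'$ independent of $j$. This contradicts \eqref{bad} and proves
the claim.

Now let $E$ be as in the lemma. By (R1), the $1/\lambda$-neighborhood
of $\partial E$ is covered by at most $C\lambda^nP(E)$ balls of
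radius $1/\lambda$. By the claim, each of them meets $G_r(E)$ in
volume at most $Cr^7\lambda^{6-n}$. Summing gives the result.
\end{proof}

\begin{proof}[Proof of Theorem A]
Put $r=2C_2/H$, $\lambda=(n+2)/\rho$ and $C_0=2(n+2)C_2$. Then
$r\leq\rho\leq1$ and $\lambda r=C_0/(\rho H)\leq1$.

Run the flow until $\max|A|=H$, as in Remark~\ref{time}, and call the
resulting domain $K^-$. Apply Lemma~\ref{min} to $K^-$ to obtain $E$.
Then apply Lemma~\ref{interpose} to $E$ to obtain $K^+$. This domain
has $|A|\leq H/2$. It respects the $r$-balls of $E$, hence the
$\rho$-balls of $E$, and hence those of $K^-$.

Taking $\phi=1$ in \eqref{step1} gives
$P(E)+\lambda|E\sd K^-|\leq P(K^-)$. Since
$E\sd K^+\subset G_r(E)$, Lemma~\ref{gap} gives
$$
r^{-1}|E\sd K^+|\leq C(\rho H)^{-6}P(K^-).
$$
Now \eqref{area} and \eqref{weighted} follow by adding \eqref{step1}
and \eqref{step2}, with $\phi=1$ in the first case, and using the
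triangle inequality for $|\cdot\sd\cdot|$. If $n\leq6$, then
$P(K^+)\leq P(E)\leq P(K^-)$.

If $K^+$ is not empty, restart the flow from it and repeat. Each
stage lasts for time at least $H^{-2}$. By \eqref{T} the process
therefore ends with the empty set after at most $TH^2$ surgeries.
\end{proof}

\section{Convergence}

In this section $K$ is a nonempty compact set, and $u$ and
$\widehat K=\{u\leq0\}$ are as in Section~1. Sets converge in the
Hausdorff sense in $\reals^{n+2}$.

\begin{thmB}
Let $H\to\infty$ along a sequence, let $\rho=\rho(H)\to0$, and let
$K_H$ be mean curvature flows with surgery with parameters
$(H,\rho)$.
\newline 1) If $(K_H)_0$ contains the $\rho$-neighborhood of $K$ and
is contained in its closed $2\rho$-neighborhood, then
$$
\lim_{H\to\infty}K_H=\widehat K.
$$
2) If $K$ is a domain and $(K_H)_0=K$, then
$\{u\leq-\rho\}\subset K_H\subset\{u\leq\rho\}$. In particular
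$K_H\to\widehat K$ whenever $\widehat K$ is the closure of $\{u<0\}$.
\newline 3) Let $K$ be a smooth domain, and let $(K_H)_0$ be $K$ or
its closed $\rho$-neighborhood. Suppose $K_H$ is given by Theorem~A
and $\rho^3H^2\to\infty$. Then
$$
\sum_i|K_i^+\sd K_i^-|\to0,\qquad
\sum_i\max\big(P(K_i^+)-P(K_i^-),0\big)\to0.
$$
Along a subsequence the area measures of $\partial(K_H)_t$ converge,
for every $t\geq0$, to an integral Brakke flow $\mu_t$ with
$\mu_0=\mu_K$ and support in $\{u=0\}$. If $(K_H)_0$ is the
$\rho$-neighborhood, then $\mu_t\geq\mu_{K_t}$ for every $t$.
\end{thmB}

\begin{rem}
Flows as in 1) exist for every compact set $K$ when $\rho\geq C_0/H$.
One applies Lemma~\ref{interpose} with $r=2C_2/H$ to the
$\rho$-neighborhood of $K$, which has finite perimeter, and then
applies Theorem~A. For smooth $K$ and large $H$ one can start from
the closed $\rho$-neighborhood itself.

The condition in 2) holds if $K$ is smooth and mean convex, since
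then $\widehat K$ shifted backwards in time lies in $\{u<0\}$. For
any smooth $K$ it holds for all but countably many of the parallel
domains $\{u_0\leq c\}$ with $|c|$ small. Indeed, it can fail only
when $c$ is a local minimum value of $u$.
\end{rem}

\begin{proof}[Proof of Theorem B]
In case 1), apply Lemma~\ref{barrier} to the weak set flows
$\{u\leq0\}$ and $\{u\geq3\rho\}$. This gives
\begin{equation}\label{sandwich}
\widehat K\subset K_H\subset\{u\leq3\rho\}.
\end{equation}
The sets on the right are compact and decrease to $\widehat K$ as
$\rho\to0$, which proves 1). In case 2) we use $\{u\leq-\rho\}$ and
$\{u\geq\rho\}$ instead. The sets $\{u\leq-\rho\}$ increase to
$\{u<0\}$, and 2) follows. In both cases the same barriers show that
the hypersurfaces $\partial(K_H)_t$ lie in $\{|u|\leq3\rho\}$.

For 3), write $\mu^H_t$ for the area measure of $\partial(K_H)_t$.
The number $m$ of surgeries is at most $TH^2$, so
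$$
m\epsilon\leq C_1T\rho^{-6}H^{-4}\to0.
$$
Consider the quantity
$$
S(t)=P((K_H)_t)+\int_0^t\!\!\int|\vec H|^2\,d\mu^H_\tau\,d\tau
+\rho^{-1}\sum_{t_i\leq t}|K_i^+\sd K_i^-|.
$$
It is constant between surgeries. By \eqref{area} it is multiplied by
at most $1+\epsilon$ at each surgery. Hence
\begin{equation}\label{energy}
S(t)\leq(1+\epsilon)^mP((K_H)_0)=P(K)+o(1)
\end{equation}
for all $t$. The total volume moved is therefore $O(\rho)$, and the
total area added is $O(m\epsilon)$. Both tend to zero.

Between surgeries $\mu^H_t$ satisfies \eqref{brakke} with equality.
Summing \eqref{weighted} over the surgeries, we find that $\mu^H_t$
satisfies \eqref{brakke} up to an error $o(1)\|\phi\|_{C^1}$,
uniformly in $s$ and $t$. It remains to pass to the limit, which we
do as in \cite[\S7]{I94}. For a nonnegative $\phi\in C^2_c$ put
$$
\mathcal B(\mu,\phi)=\int\big(\nabla\phi\cdot\vec H
-\phi|\vec H|^2\big)\,d\mu.
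$$
The integrand is at most $|\nabla\phi|^2/4\phi\leq C\sup|D^2\phi|$,
so $\mathcal B(\mu_t^H,\phi)\leq C_\phi$. Thus, for $\phi$
independent of time, $t\mapsto\mu^H_t(\phi)-C_\phi t$ is
nonincreasing up to an error $o(1)$. Helly's selection argument,
applied to a countable dense set of such $\phi$, gives a subsequence
along which $\mu^H_t$ converges to a measure $\mu_t$ for every $t$.
Clearly $\mu_0=\mu_K$, and the support lies in $\{u=0\}$.

By \eqref{energy} and Fatou's lemma,
$\liminf\int|\vec H|^2\,d\mu^H_\tau$ is an integrable function of
$\tau$. For almost every $\tau$, Allard's compactness
theorem~\cite{Al72} then shows that $\mu_\tau$ is the weight of an
integral varifold, and $\vec H$ is square integrable in space-time by
lower semicontinuity.

To verify \eqref{brakke} we may assume that $\phi$ is bounded below
by a positive constant on a fixed compact set containing all the
$K_H$. The general case follows by approximation. Fix $\tau$. Along
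any subsequence on which $\mathcal B(\mu^H_\tau,\phi)$ is bounded
below, $\int|\vec H|^2\,d\mu_\tau^H$ is bounded, and so the varifolds
converge to the one determined by $\mu_\tau$. The first term of
$\mathcal B$ then converges, and the second is upper semicontinuous.
Hence
$$
\limsup_{H\to\infty}\mathcal B(\mu^H_\tau,\phi)
\leq\mathcal B(\mu_\tau,\phi)
$$
for almost every $\tau$. Since
$\mathcal B(\mu^H_\tau,\phi)\leq C_\phi$, Fatou's lemma gives
\eqref{brakke} for $\mu_t$.

Finally, if $(K_H)_0$ is the $\rho$-neighborhood of $K$, then
\eqref{sandwich} shows that $(K_H)_t\to K_t$ in $L^1$ for every $t$.
Lower semicontinuity of perimeter gives $\mu_t\geq\mu_{K_t}$.
\end{proof}

\end{document}
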